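\documentclass[10pt]{amsart}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks,citecolor=blue]{hyperref}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\il}{\langle}
\newcommand{\ir}{\rangle}
\newcommand{\sA}{\mathcal{A}}
\newcommand{\sD}{\mathcal{D}}
\newcommand{\sE}{\mathcal{E}}
\newcommand{\sH}{\mathcal{H}}
\newcommand{\sJ}{\mathcal{J}}
\newcommand{\sX}{\mathcal{X}}
\newcommand{\Col}{\mathsf{C}}
\newcommand{\Sm}{\mathsf{S}}
\newcommand{\mx}{\mathsf{m}}
\newcommand{\bn}{\bar\nabla}
\newcommand{\be}{\mathbf{e}}
\newcommand{\bi}{\mathbf{i}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{condition}{Condition}[section]
\newtheorem{remark}{Remark}[section]
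\allowdisplaybreaks

\begin{document}
\title[LDP for Kac's System without Angular Cutoff]{Large Deviations of Stochastic Currents and Collision Fluxes for Kac's Particle System without Angular Cutoff}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider Kac's particle system for the spatially homogeneous Boltzmann equation with a collision kernel that is not integrable in the deflection angle. The empirical flux of collisions then has infinite mass in the limit, and the evolution of the empirical measure is carried by a stochastic current. We prove a joint large deviation principle (LDP) for the empirical measure, the flux and the current. The rate function is explicit, and the upper and lower bounds match on all paths. The result covers every repulsive inverse power law that decays faster than the Coulomb force, that is, hard, Maxwellian, moderately soft and very soft potentials. Earlier large deviation bounds for this system require an angular cutoff. As a consequence, every H-solution of the Boltzmann equation with such a kernel satisfies the H-theorem with equality. The proof adapts the weak convergence treatment of stochastic currents of Budhiraja and Conroy (2020), and combines it with a Gaussian smoothing of collisions that leaves deflection angles unchanged.
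\end{abstract}

\maketitle

\section{Introduction}

Let $V_1,\dots,V_N$ be velocities in $\R^3$ that evolve over a time interval $[0,T]$ by random elastic collisions. Each pair of particles, with velocities $(v,v_*)$, jumps at rate $N^{-1}B(v-v_*,\sigma)\,d\sigma$, $\sigma\in S^2$, to
\begin{equation}\label{eq:coll}
v'=\frac{v+v_*}{2}+\frac{|v-v_*|}{2}\sigma,\qquad v_*'=\frac{v+v_*}{2}-\frac{|v-v_*|}{2}\sigma .
\end{equation}
This is Kac's model \cite{Kac} for the spatially homogeneous Boltzmann equation
\begin{equation}\label{eq:boltz}
\partial_tf(v)=\int_{\R^3\times S^2}B(v-v_*,\sigma)\big(f(v')f(v_*')-f(v)f(v_*)\big)\,dv_*\,d\sigma .
\end{equation}
For molecules that repel with a force proportional to the power $-p$ of their distance, $p>2$, the kernel depends on the deflection angle $\theta$ as
\begin{equation}\label{eq:power}
B=|v-v_*|^\gamma b(\theta),\qquad b(\theta)\asymp\theta^{-2-\nu},\qquad \gamma=\frac{p-5}{p-1},\qquad \nu=\frac{2}{p-1};
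\end{equation}
see \cite{VilRev}. None of these kernels is integrable in $\sigma$. Convergence of the empirical measure $\mu^N_t=N^{-1}\sum_i\delta_{V_i(t)}$ to a solution of \eqref{eq:boltz} has been proved for such kernels in \cite{MM} for $\gamma=0$, in \cite{Hey1} for hard potentials, and in \cite{FM} for moderately soft potentials.

Our subject is the probability that $\mu^N$ follows some other path. This question has been studied under Grad's cutoff assumption $\int B\,d\sigma<\infty$, mostly for $\mu^N$ together with the \emph{empirical flux} $Q^N$, which gives mass $1/N$ to each collision. L\'eonard \cite{Leo} proved a large deviation upper bound for cutoff Maxwellian molecules and hard spheres. Lower bounds on restricted classes of paths were obtained by Basile, Benedetto, Bertini and Orrieri \cite{BBBO} for a related walk, and by Heydecker \cite{Hey2} for Kac's model. The paper \cite{Hey2} also shows that the predicted rate function fails on paths whose energy increases, such as the solutions of Lu and Wennberg \cite{LW}. Basile, Benedetto, Bertini and Caglioti \cite{BBBC} added a term that charges for such an increase. For hard spheres they proved the upper bound with this functional, and the lower bound for fluxes with a finite second moment and for a class of Lu--Wennberg solutions. We know of no large deviation bound, upper or lower, for any of the kernels \eqref{eq:power}.

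Without cutoff, the limiting flux has infinite mass, and the balance equation that links it to the density holds only through cancellations between a collision and its reverse. When $\gamma<-2$, even the averaged effect of the collisions on a smooth test function is unbounded near $v=v_*$. The object that retains the cancellations is the \emph{stochastic current}
\begin{equation}\label{eq:current}
\il\sJ^N,\varphi\ir=\frac1N\sum_{i=1}^N\sum_{0<t\le T}\int_{[V_i(t-),V_i(t)]}\varphi(t,v)\cdot dv ,
\end{equation}
in which a vector field $\varphi$ is integrated along the chord of each jump. It satisfies $\partial_t\mu^N+\nabla\cdot\sJ^N=0$ exactly. It is the jump analogue of the currents of Flandoli, Gubinelli, Giaquinta and Tortorelli \cite{FGGT}, whose large deviations for mean field diffusions with small noise were studied by Orrieri \cite{Orr} and by Budhiraja and Conroy \cite{BC}.

We follow the strategy of \cite{BC}. A variational representation reduces the LDP to ordinary weak convergence of controlled systems of bounded cost. The current is estimated one Fourier mode at a time, and a compact Sobolev embedding turns these estimates into tightness in a strong topology. No bound on the total variation of the current is needed, which is why the strategy suits kernels without cutoff.

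Our main result, Theorem \ref{main}, is a full LDP for $(\mu^N,Q^N,\sJ^N)$ for a class of kernels that contains \eqref{eq:power} for every $p>2$. The initial velocities are independent with Gaussian tails. The kernel is truncated at a level that tends to infinity at an arbitrary rate, and Corollary \ref{cor:nocut} removes the truncation at fixed $N$. The rate function has the form found in \cite{BBBC}, on paths of finite dissipation. Corollary \ref{cor:entropy} deduces that the entropy inequality for Villani's H-solutions \cite{Vil} is always an equality.

For the upper bound, the estimates on the current come from a decomposition into a forward and a backward martingale, as in Lyons and Zheng \cite{LZ}. The singular drift cancels in this decomposition. The lower bound requires approximating an arbitrary path of finite cost by regular paths of nearly the same cost, and this is the main part of the work. Gaussian convolution is the natural smoothing, since it commutes with collisions; it was used in this way for bounded kernels by Erbar \cite{Erb}. However, the reference flux now has infinite mass, so a slight distortion of the deflection angles or of the factor $|v-v_*|^\gamma$ can have infinite cost. We realize the convolution as a random translation, dilation and rotation of a whole collision. This preserves its angle. When $v$ is close to $v_*$ the rotation is nearly uniform, which erases the direction of the collision and compensates for the singularity of the kernel. Large velocities are replaced by a reservoir of seven atoms. All truncation errors are then produced by additional collisions, at a logarithmic cost per collision, through a quantitative form of the characterization of collision invariants.

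Large deviations have also been studied for spatially dependent kinetic models, by Rezakhanlou \cite{Rez} for discrete velocities and by Bodineau, Gallagher, Saint-Raymond and Simonella \cite{BGSS} for Newtonian hard spheres over short times. Feliachi and Bouchet \cite{FB} derive formally the rate function associated with the Landau equation. For the related gradient flow structure of that equation, see \cite{CDDW,DH}.

\subsection{Organization.}
Section \ref{sec:prelim} gives the assumptions, the rate function and the results. Section \ref{sec:laplace} derives the results from three lemmas, which are proved in Section \ref{sec:key}. Four auxiliary statements are proved in the Appendix.

\subsection{Notation.}
We write $\il\mu,\phi\ir$ for the action of a measure or a distribution on a function, and $\il z\ir=(1+|z|^2)^{1/2}$. The standard basis of $\R^3$ is $\be_1,\be_2,\be_3$, and $\mathbb B_R$ is the closed ball of radius $R$. The space $\mathcal P(\R^3)$ of probability measures carries the weak topology. Relative entropy is denoted by $H(\cdot|\cdot)$, and $\sE(\mu)=\il\mu,|v|^2\ir$. We put $\sH(\mu)=\int f\log f$ if $\mu$ has a density $f$, and $\sH(\mu)=\infty$ otherwise. A Maxwellian is a centered isotropic Gaussian density. Constants $C$ may change from line to line.

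Let $\ell(y)=y\log y-y+1$ for $y\ge0$, and let $h(y)=\ell(1+|y|)$ for $y\in\R$. We shall use the elementary inequalities
\begin{gather}
h(y)\le\ell(1+y)\le3h(y)\ \ (y\ge-1),\qquad h(y+\tilde y)\le2h(y)+2h(\tilde y),\qquad h(cy)\le(c+c^2)h(y)\ \ (c\ge0),\label{eq:h}\\
L|\psi y|\le h(y)+\big(e^{L|\psi|}-1-L|\psi|\big)\le h(y)+e^L\psi^2\qquad(L>0,\ |\psi|\le1).\label{eq:young}
\end{gather}

\section{Preliminaries and Main Result}\label{sec:prelim}

For $x=(v,v_*)\in\R^6$ let $w=(v+v_*)/2$ and $z=v-v_*=r\hat z$, where $r=|z|$. Let $\theta$ be the angle between $\hat z$ and $\sigma$. Replacing $\sigma$ by $-\sigma$ in \eqref{eq:coll} only relabels the particles, so as usual we restrict to $\theta\le\pi/2$. The space of collisions is
\[
\Col=\{(x,\sigma):z\ne0,\ 0<\theta\le\pi/2\},\qquad \Col_T=[0,T]\times\Col .
\]
These spaces carry the measures $dx\,d\sigma$ and $dt\,dx\,d\sigma$. An unlabeled integral of a function of collisions is over $\Col_T$.

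All functions and measures on $\Col_T$ are taken to be invariant under the exchange of the two particles, $(\hat z,\sigma)\mapsto(-\hat z,-\sigma)$. The \emph{reversal} $(\hat z,\sigma)\mapsto(\sigma,\hat z)$ interchanges $x$ and $x'=(v',v_*')$. It preserves $w$, $r$, $\theta$, $|x|$ and $dx\,d\sigma$. We write $\psi'$ for the composition of $\psi$ with the reversal, and call $\psi$ \emph{even} if $\psi'=\psi$ and \emph{odd} if $\psi'=-\psi$. The basic odd function is
\[
\bn\phi=\phi(v')+\phi(v_*')-\phi(v)-\phi(v_*).
\]
It vanishes when $\phi$ is a \emph{collision invariant}, that is, a linear combination of $1$, $v_1$, $v_2$, $v_3$ and $|v|^2$.

\subsection{Main Conditions.}

\begin{condition}\label{cond:B}
$B=|z|^\gamma b(\theta)$, where $b$ is continuous on $(0,\pi/2]$ and
\[
C^{-1}\theta^{-2-\nu}\le b(\theta)\le C\theta^{-2-\nu},\qquad 0<\nu<2,\qquad -3<\gamma<2-\nu .
\]
\end{condition}

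The kernels \eqref{eq:power} satisfy this condition for all $p>2$. Put $\alpha=(\gamma+\nu)_+<2$ and
\[
\omega=\min\{1,\ \theta|z|,\ \theta|z|^2\}.
\]
Direct integration gives
\begin{equation}\label{eq:omega}
\int\omega^2B\,d\sigma\le C\min\{|z|^{4+\gamma},\il z\ir^\alpha\}.
\end{equation}

\begin{condition}\label{cond:init}
The initial velocities are independent with a common density $f^{\rm in}$. For some $\beta>0$, the function $\log f^{\rm in}(v)+\beta|v|^2$ is locally bounded and is $o(|v|^2)$ at infinity.
\end{condition}

Fix any sequence $1\le K_N\to\infty$. Let $P^N$ be the law of the jump process \eqref{eq:coll} with the bounded kernel $B_N=B\wedge K_N$, in which particles with equal velocities do not collide. Its momentum and its energy $\sE^N=\sE(\mu^N_t)$ are constant in time.

\subsection{Stochastic Currents}
The empirical flux is
\[
Q^N=\frac1{2N}\sum_{\text{collisions}}\big(\delta_{(t,v,v_*,\sigma)}+\delta_{(t,v_*,v,-\sigma)}\big),
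\]
where $v,v_*$ are the incoming velocities. We view it in the space $\mathcal M$ of nonnegative Radon measures on $\Col_T$, with the vague topology. Such measures may have infinite mass near $\theta=0$ and near $z=0$.

The current \eqref{eq:current} can be written as $\il\sJ^N,\varphi\ir=\il Q^N,\varphi^\sharp\ir$. Here, with $z_u=z+u(z'-z)$,
\[
\varphi^\sharp=\frac{z'-z}{2}\cdot\int_0^1\Big[\varphi\Big(t,w+\frac{z_u}2\Big)-\varphi\Big(t,w-\frac{z_u}2\Big)\Big]du .
\]
The function $\varphi^\sharp$ is odd, and $(\nabla\phi)^\sharp=\bn\phi$. Since $|z'-z|\le\theta|z|$,
\begin{equation}\label{eq:test}
|\bn\phi|\le C\|\phi\|_{C^2}\,\omega,\qquad |\varphi^\sharp|\le C_R\|\varphi\|_{C^1}\,\omega\quad\text{if $\varphi$ is supported in }\R\times\mathbb B_R .
\end{equation}
Fix $s>3$. Then $\Xi^N=(\mu^N,Q^N,\sJ^N)$ is a random element of the Polish space
\[
\sX=D([0,T],\mathcal P(\R^3))\times\mathcal M\times H^{-s}_{\rm loc}(\R^4,\R^3).
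\]
The first factor has the Skorokhod topology. The last has the strong topology given by the seminorms $\|\zeta\sJ\|_{H^{-s}}$, $\zeta\in C_c^\infty(\R^4)$.

\subsection{Rate Function}
Suppose that $\mu_t$ has a density $f_t$ for a.e.\ $t$. The typical flux along $\mu$, the dissipation of $\mu$, and the cost of a flux density $q\ge0$ are
\[
a=\tfrac12Bf_t(v)f_t(v_*),\qquad \sD(\mu)=\int\big(\sqrt a-\sqrt{a'}\big)^2,\qquad \sA(q|a)=\int a\,\ell(q/a).
\]
Where $a=0$, the last integrand is $0$ if $q=0$ and $\infty$ otherwise. It is convex and homogeneous of degree one in $(q,a)$, hence subadditive. We split a flux of finite cost into an even part and a net part:
\begin{equation}\label{eq:split}
q=q\wedge q'+j,\qquad q\wedge q'=(1+y_0)a,\qquad j=(q-q')_+=y_1a,
\end{equation}
with $y_0=y_1=0$ where $a=0$. The next lemma is proved in the Appendix.

\begin{lemma}\label{lem:net}
If $\sup_t\sE(\mu_t)$, $\sD(\mu)$ and $\sA(q|a)$ are finite, then so are $\int(h(y_0)+h(y_1))a$ and $\int\omega j$.
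\end{lemma}

\begin{definition}\label{def:adm}
A pair $(\mu,Q)$ is \emph{admissible} if the following hold.
\begin{enumerate}[(i)]
\item The path $\mu$ is continuous, $\sup_t\sE(\mu_t)<\infty$, and $\il\mu_t,v\ir$ is constant.
\item $\mu_t$ has a density for a.e.\ $t$, and $\sD(\mu)<\infty$.
\item $Q$ has a density $q$, and $\sA(q|a)<\infty$.
\item $\il\mu_t-\mu_0,\phi\ir=\int_0^t\int_\Col\bn\phi\;j$ for all $t\in[0,T]$ and $\phi\in C_c^\infty(\R^3)$.
\end{enumerate}
For such a pair we define a current $\sJ_Q$ by $\il\sJ_Q,\varphi\ir=\int\varphi^\sharp j$, and we set
\begin{equation}\label{eq:rate}
I_0(\mu,Q)=H(\mu_0|f^{\rm in})+\beta\Big(\sup_{0\le t\le T}\sE(\mu_t)-\sE(\mu_0)\Big)+\sA(q|a).
\end{equation}
For all other pairs $I_0=\infty$.
\end{definition}

The integrals against $j$ converge absolutely by \eqref{eq:test} and Lemma \ref{lem:net}. Define $I(\mu,Q,\sJ)=I_0(\mu,Q)$ if $(\mu,Q)$ is admissible and $\sJ=\sJ_Q$, and $I(\mu,Q,\sJ)=\infty$ otherwise.

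\subsection{Main Results}

\begin{theorem}[LDP]\label{main}
Under Conditions \ref{cond:B} and \ref{cond:init}, the function $I$ has compact sublevel sets in $\sX$. Moreover, for every sequence $K_N\to\infty$ the following hold.
\begin{enumerate}[(i)]
\item For each closed $\mathsf F\subset\sX$, $\ \limsup_{N\to\infty}\frac1N\log P^N(\Xi^N\in \mathsf F)\le-\inf_{\mathsf F}I$.
\item For each open $\mathsf O\subset\sX$, $\ \liminf_{N\to\infty}\frac1N\log P^N(\Xi^N\in \mathsf O)\ge-\inf_{\mathsf O}I$.
\end{enumerate}
\end{theorem}

By contraction, $\mu^N$ alone satisfies the LDP with rate function $\inf_QI_0(\cdot,Q)$. Since $K_N$ is arbitrary, the truncation can also be removed before $N$ tends to infinity.

\begin{corollary}\label{cor:nocut}
Assume Conditions \ref{cond:B} and \ref{cond:init}. For each fixed $N$, the laws of $\Xi^N$ for the kernels $B\wedge K$, $K\ge1$, are tight. If $\tilde\Xi^N$ is any weak limit point as $K\to\infty$, then the sequence $\{\tilde\Xi^N\}$ satisfies the LDP with speed $N$ and rate function $I$.
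\end{corollary}

\begin{remark}\label{rem:H}
When $q=a$, Definition \ref{def:adm}(iv) reads
\[
\il f_t-f_0,\phi\ir=\frac14\int_0^t\int_\Col B\,(ff_*-f'f_*')\,\bn\phi .
\]
This is the weak form of \eqref{eq:boltz} used in \cite{Vil}. By an \emph{H-solution} we mean a weakly continuous path of probability densities that satisfies it, has finite initial entropy, bounded energy and constant momentum, and whose entropy production
\[
D(f_t)=\frac14\int_\Col B\,(ff_*-f'f_*')\log\frac{ff_*}{f'f_*'}
\]
is integrable in time. Since $4(\sqrt a-\sqrt{a'})^2\le(a-a')\log(a/a')$, every H-solution forms an admissible pair with its typical flux.
\end{remark}

\begin{corollary}\label{cor:entropy}
Assume Condition \ref{cond:B}. Every admissible pair with $\sH(\mu_0)<\infty$ satisfies
\[
\sH(\mu_T)+\sA(q'|a)=\sH(\mu_0)+\sA(q|a).
\]
In particular, every H-solution satisfies $\sH(f_t)+\int_0^tD(f_u)\,du=\sH(f_0)$ for all $t$.
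\end{corollary}

\section{Laplace Asymptotics and Variational Representation}\label{sec:laplace}

Conditions \ref{cond:B} and \ref{cond:init} are assumed from now on. Once $I$ is known to have compact sublevel sets, Theorem \ref{main} is equivalent (see \cite[Section 1.2]{DE}) to the statement that
\begin{equation}\label{eq:laplace}
\lim_{N\to\infty}-\frac1N\log E^N\big[e^{-NF(\Xi^N)}\big]=\inf_{\sX}\,(F+I)
\end{equation}
for all bounded continuous $F:\sX\to\R$.

\subsection{Variational Representation}
We use the representation \cite[Proposition 1.4.2]{DE}
\begin{equation}\label{eq:rep}
-\frac1N\log E^N\big[e^{-NF(\Xi^N)}\big]=\min_{\bar P^N}\Big\{\bar E^N\big[F(\Xi^N)\big]+\frac1NH(\bar P^N|P^N)\Big\}.
\end{equation}
The minimum is over all laws $\bar P^N$ on the path space of the particles. We call them controlled laws.

\subsection{Tightness Properties.}
Both bounds rest on the following lemma, which is proved in Section \ref{sec:tight}.

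\begin{lemma}\label{lem:tight}
Suppose that $H(\bar P^N|P^N)\le CN$ along a sequence of values of $N$ tending to infinity.
\begin{enumerate}[(i)]
\item The laws of $\Xi^N$ under $\bar P^N$ are tight in $\sX$.
\item If they converge to the law of $\Xi$, then $E[I(\Xi)]\le\liminf_NN^{-1}H(\bar P^N|P^N)$.
\end{enumerate}
\end{lemma}

\subsection{Proof of the Upper Bound}
Let $\bar P^N$ attain the minimum in \eqref{eq:rep}. Then $H(\bar P^N|P^N)\le2N\|F\|_\infty$. Choose a subsequence along which \eqref{eq:rep} tends to its lower limit and, by Lemma \ref{lem:tight}(i), $\Xi^N$ converges in law to some $\Xi$. By Lemma \ref{lem:tight}(ii), that lower limit is at least $E[F(\Xi)+I(\Xi)]\ge\inf(F+I)$. \qed

\subsection{Proof of the Lower Bound}
We first describe the paths for which a control can be written down.

\begin{definition}\label{def:reg}
Let $g_t=\mx e^{\vartheta_t}$ be probability densities, where $\mx$ is a Maxwellian and $\sup_t\|\vartheta_t\|_{C^2}<\infty$, and let $G=g\otimes g$. The pair $(g,q)$ is \emph{regular} if $q=\frac12G(Bk+u)$ with nonnegative $k$ and $u$ such that:
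\begin{enumerate}[(a)]
\item $Gk$ is even, $k$ is bounded, and $k=1\wedge(G'/G)$ outside a compact subset of $\Col_T$;
\item $u\le\tau(t)(B\wedge1)$ for some $\tau\ge2$ with $\int_0^T\tau\log\tau\,dt<\infty$;
\item $\il g_t-g_0,\phi\ir=\frac12\int_0^t\int_\Col\bn\phi\;uG$ for all $t$ and all $\phi\in C_c^\infty(\R^3)$.
\end{enumerate}
\end{definition}

For a regular pair $G'/G=e^{\bn\vartheta}$, so $|G'/G-1|+|k-1|\le C\omega$ by \eqref{eq:test}. Together with \eqref{eq:h} and the bound $h(y)\le y\log(1+y)$ for $y\ge0$, this gives
\begin{equation}\label{eq:regcost}
(B\wedge K)\,\ell\Big(k+\frac u{B\wedge K}\Big)\le C\big(B\omega^2+\tau\log\tau\big),\qquad1\le K\le\infty .
\end{equation}
Since $uG$ has moments of all orders, $g$ conserves momentum and energy. Regular pairs are therefore admissible. The next two lemmas are proved in Sections \ref{sec:lln} and \ref{sec:dense}.

\begin{lemma}\label{lem:lln}
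For each regular pair $(g,q)$ there are controlled laws $\bar P^N$ under which $(\mu^N,Q^N)\to(g,q)$ in probability, and for which $N^{-1}H(\bar P^N|P^N)\to I_0(g,q)$.
\end{lemma}

\begin{lemma}\label{lem:dense}
If $I_0(\mu,Q)<\infty$, there are regular pairs $(g^n,q^n)\to(\mu,Q)$ with $\limsup_nI_0(g^n,q^n)\le I_0(\mu,Q)$.
\end{lemma}

Let $\Xi=(\mu,Q,\sJ_Q)$ be a point with $I(\Xi)<\infty$. The two lemmas and a diagonal argument give controlled laws with $\limsup_NN^{-1}H(\bar P^N|P^N)\le I(\Xi)$ under which $(\mu^N,Q^N)\to(\mu,Q)$ in probability. By Lemma \ref{lem:tight}, $\Xi^N$ is tight and $I$ is a.s.\ finite at each limit point. Hence the limiting current can only be $\sJ_Q$. We have found controlled laws such that
\begin{equation}\label{eq:recovery}
\Xi^N\to\Xi\ \text{ in $\bar P^N$-probability},\qquad\limsup_{N\to\infty}\frac1NH(\bar P^N|P^N)\le I(\Xi).
\end{equation}
Inserting them in \eqref{eq:rep} shows that the upper limit of \eqref{eq:rep} is at most $F(\Xi)+I(\Xi)$. This completes the proof of \eqref{eq:laplace}. \qed

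\subsection{Rate Function Property}
Lemma \ref{lem:tight} and \eqref{eq:recovery} are the two halves of a $\Gamma$-convergence statement, in the manner of \cite{Mar}, and compactness follows from them. Let $I(\Xi_n)\le l$ for all $n$. By \eqref{eq:recovery} there are $N_n\uparrow\infty$ and controlled laws of relative entropy at most $N_n(l+1/n)$ under which the distance from $\Xi^{N_n}$ to $\Xi_n$ tends to zero in probability. By Lemma \ref{lem:tight}(i), $\Xi^{N_n}$ converges in law along a subsequence. The point masses $\delta_{\Xi_n}$ have the same limit. That limit is therefore a point mass $\delta_\Xi$, and $\Xi_n\to\Xi$ along the subsequence. Lemma \ref{lem:tight}(ii) gives $I(\Xi)\le l$. This finishes the proof of Theorem \ref{main}. \qed

\subsection{Removal of the Truncation}
We prove Corollary \ref{cor:nocut}. Let $\mx_*$ be the Maxwellian proportional to $e^{-\beta|v|^2/2}$, and let $P_*^N$ be the law of the process started from $\mx_*^{\otimes N}$. This process is stationary and reversible, because the kernel is even. Condition \ref{cond:init} gives $f^{\rm in}\le C\mx_*$, and so
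\begin{equation}\label{eq:dom}
P^N\le C^NP_*^N .
\end{equation}
Fix $N$. The drift and the predictable bracket of $V_i$ have time derivatives bounded by $C\sum_{j\ne i}(|V_i-V_j|^{\gamma+1}+|V_i-V_j|^{\gamma+2})$. By \eqref{eq:dom} and $\gamma>-3$, this quantity is bounded in $L^{3/2}$, uniformly in $t$ and $K$. Aldous' criterion gives tightness of the velocities, hence of $\mu^N$. The moment bounds on $Q^N$ and $\sJ^N$ in Section \ref{sec:tighti}, applied with $\bar P^N=P^N$, do not depend on the truncation level. Thus $\Xi^N$ is tight.

Now fix a bounded continuous $F$. For each $N$ choose $K_N\ge N$ such that $\log E^N[e^{-NF(\Xi^N)}]$ is within $1$ of $\log E[e^{-NF(\tilde\Xi^N)}]$. Then \eqref{eq:laplace} for this sequence $K_N$ gives \eqref{eq:laplace} for $\tilde\Xi^N$. \qed

\subsection{Entropy Balance}
We prove Corollary \ref{cor:entropy} by time reversal; see \cite{GH} for this way of deriving an entropy identity from matching large deviation bounds. Take $f^{\rm in}$ to be a Maxwellian, so that $P^N$ is reversible. On admissible pairs,
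\[
I_0(\mu,Q)=\sH(\mu_0)+\beta\sup_t\sE(\mu_t)+\sA(q|a)+\text{const}.
\]
Reverse time in the controlled laws \eqref{eq:recovery}. Their relative entropy is unchanged, and $(\mu^N,Q^N)$ now converges to the reversed pair $(\mu_{T-t},q'_{T-t})$. By Lemma \ref{lem:tight}, the value of $I_0$ at the reversed pair is at most $I_0(\mu,Q)$. Reversing once more gives equality, which is the first assertion. For an H-solution take $q=a$. Then $\sA(a|a)=0$, and
\[
\sA(a'|a)=\frac12\int(a-a')\log\frac a{a'}=\int_0^TD(f_t)\,dt.
\]
Finally, $T$ may be replaced by any earlier time. \qed

\section{Proofs of Key Lemmas}\label{sec:key}

Under $P^N$ and under $P^N_*$, the compensator of $Q^N$ is the measure
\[
A^N=\tfrac12B_N\,dt\,\mu_t^N(dv)\,\mu_t^N(dv_*)\,d\sigma\quad\text{on }\Col_T .
\]
For bounded measurable $\psi$, the process
\begin{equation}\label{eq:expmart}
\exp\big\{N\il Q^N,\psi1_{[0,t]}\ir-N\il A^N,(e^\psi-1)1_{[0,t]}\ir\big\}
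\end{equation}
is a martingale. We begin with an estimate for odd $\psi$ in which only the second moment of $\psi$ appears. Put
\[
[\psi]=\sup_{t,x}\frac1{1+|x|^2}\int\psi^2B\,d\sigma .
\]
By \eqref{eq:omega}, $[\omega]<\infty$.

\begin{lemma}\label{lem:LZ}
Let $\psi$ be bounded and odd. Then
\begin{equation}\label{eq:LZ1}
E_*^N\exp\big\{N\il A^N,1-e^\psi\ir\big\}\le1 .
\end{equation}
Suppose also that $|\psi|\le1$. For $[t_0,t_0+\delta]\subset[0,T]$ let $X=\sup_{t_0\le t\le t_0+\delta}|\il Q^N,\psi1_{(t_0,t]}\ir|$. Then for all $L>0$,
\begin{equation}\label{eq:LZ2}
E_*^N\exp\Big\{N\Big(\frac L3X-e^L\delta[\psi](1+\sE^N)\Big)\Big\}\le5 .
\end{equation}
\end{lemma}

\begin{proof}
Running time backwards preserves $P_*^N$ and replaces every collision by its reversal. Apply \eqref{eq:expmart} to the process, and to the reversed process with the test function $\psi(T-t,\cdot)$. Since $\psi$ is odd, both of the variables $\exp\{\pm N\il Q^N,\psi\ir-N\il A^N,e^\psi-1\ir\}$ have mean one. The Cauchy--Schwarz inequality gives \eqref{eq:LZ1}.

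For \eqref{eq:LZ2} we may take $t_0=0$, by stationarity. Write $J_t=\il Q^N,\psi1_{(0,t]}\ir$, $C_t=\il A^N,\psi1_{(0,t]}\ir$, and
\[
M_t=J_t-C_t,\qquad\hat M_t=(J_\delta-J_t)+(C_\delta-C_t),\qquad\Upsilon=e^L\delta[\psi](1+\sE^N).
\]
The integral of $e^{\pm L\psi}-1\mp L\psi$ against $A^N$ over $[0,\delta]$ is at most $\Upsilon$. Doob's inequality for \eqref{eq:expmart} therefore gives
\[
P_*^N\Big(L\sup_{t\le\delta}|M_t|\ge\Upsilon+y\Big)\le2e^{-Ny},\qquad y>0 .
\]
The same argument for the process reversed on $[0,\delta]$ gives this bound for $\hat M$. Since $2J_t=M_t+\hat M_0-\hat M_t$, the variable $Y=\frac23LX-\Upsilon$ satisfies $P_*^N(Y\ge y)\le4e^{-Ny}$. Hence $E_*^Ne^{NY/2}\le5$, which implies \eqref{eq:LZ2}.
\end{proof}

\subsection{Proof of Lemma \ref{lem:tight}}\label{sec:tight}
By \eqref{eq:dom} we also have $H(\bar P^N|P_*^N)\le CN$. Let $P$ stand for $P^N$ or $P_*^N$. If $E_Pe^{NX_i}\le c$ for $1\le i\le n$, the entropy inequality gives
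\begin{equation}\label{eq:max}
\bar E^N\max_{i\le n}X_i\le\frac1N\big(H(\bar P^N|P)+\log(nc)\big).
\end{equation}

\subsubsection{Proof of Lemma \ref{lem:tight}(i)}\label{sec:tighti}
Applying \eqref{eq:max} to $\beta\sE^N/4-C$ shows that $\bar E^N\sE^N\le C$. For $\psi\in C_c(\Col_T)$ with $\psi\ge0$, the quantity $\il A^N,e^\psi-1\ir$ is bounded by a constant. So \eqref{eq:expmart} and \eqref{eq:max} give $\bar E^N\il Q^N,\psi\ir\le C_\psi$. Thus $\sE^N$ and $Q^N$ are tight.

Let $\phi\in C_c^\infty(\R^3)$, normalized so that $|\bn\phi|\le\omega$. The increments of $\il\mu_t^N,\phi\ir$ are those of $\il Q^N,\bn\phi\,1_{[0,t]}\ir$. Divide $[0,T]$ into $n$ equal intervals, and let $X_1,\dots,X_n$ be the corresponding variables of Lemma \ref{lem:LZ}. By \eqref{eq:LZ2} and \eqref{eq:max},
\[
\limsup_{N\to\infty}\bar E^N\max_{i\le n}X_i\le\frac CL\Big(1+\frac{e^L}n\Big).
\]
Let $n\to\infty$ and then $L\to\infty$. It follows that $\il\mu^N,\phi\ir$ is tight and has continuous limit points. The bound on $\sE^N$ gives compact containment. By Jakubowski's criterion \cite{Jak}, $\mu^N$ is tight, and its limit points are continuous.

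For the current we use the Fourier argument of \cite{BC,FGGT}. Fix $s'\in(3,s)$ and $\zeta\in C_c^\infty(\R^4)$. If $\varphi$ is the real or imaginary part of $\zeta e^{i\xi\cdot(t,v)}\be_l$, then $|\varphi^\sharp|\le C_\zeta\il\xi\ir\omega$ by \eqref{eq:test}. Since $\il\xi\ir^{2-2s'}$ is integrable on $\R^4$, we can write
\[
\|\zeta\sJ^N\|_{H^{-s'}}=C_\zeta Y,\qquad Y^2=\int\il Q^N,\psi_\iota\ir^2\,\pi(d\iota),
\]
where $\pi$ is a probability measure on an index set and each $\psi_\iota$ is odd with $|\psi_\iota|\le\omega$. The map $y\mapsto\cosh(N\sqrt y/3)$ is convex. Jensen's inequality and \eqref{eq:LZ2} with $L=1$ give
\[
E_*^N\exp\{N(Y/3-C(1+\sE^N))\}\le10 .
\]
By \eqref{eq:max}, $\bar E^N\|\zeta\sJ^N\|_{H^{-s'}}\le C_\zeta$. By Rellich's theorem, bounded subsets of $H^{-s'}_{\rm loc}$ are relatively compact in $H^{-s}_{\rm loc}$. Hence $\sJ^N$ is tight. \qed

\subsubsection{Proof of Lemma \ref{lem:tight}(ii)}
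Pass to a subsequence along which $N^{-1}H(\bar P^N|P^N)$ tends to its lower limit $l$ and $(\Xi^N,\sE^N)$ converges in law to $(\mu,Q,\sJ,\sE^\infty)$. Then $\mu$ is continuous and $\sup_t\sE(\mu_t)\le\sE^\infty$. The momentum of $\mu_t$ is constant, since the energy bound makes $v$ uniformly integrable. This gives Definition \ref{def:adm}(i).

We use \eqref{eq:max} in the following form. Let $\Phi_1=0,\Phi_2,\dots$ be functions that are a.s.\ continuous at the limit. Suppose that for each $i$ we have $E_P\exp\{N\Phi_i(\Xi^N,\sE^N)\}\le1$ for all large $N$. Fatou's lemma for finite maxima, followed by monotone convergence, gives
\begin{equation}\label{eq:sup}
E\sup_i\Phi_i(\mu,Q,\sJ,\sE^\infty)\le\liminf_{N\to\infty}\frac1NH(\bar P^N|P).
\end{equation}
Each supremum below can be restricted to a countable family. Note also that for $\psi\in C_c(\Col_T)$ and large $N$ we have $B_N=B$ on the support of $\psi$. Then $\il A^N,\psi\ir$ is a continuous function of $\mu^N$ that does not depend on $N$.

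\smallskip
{\it Step 1: dissipation.} Take $P=P_*^N$. The functions $\il\mu_t,\phi\ir-\log\il\mx_*,e^\phi\ir$, $\phi\in C_b(\R^3)$, give $EH(\mu_t|\mx_*)\le C$ for each $t$. So, almost surely, $\mu_t$ has a density for a.e.\ $t$. By \eqref{eq:LZ1} we may also use the functions
\[
\int(1-e^\psi)a=\frac12\int\big(a+a'-e^\psi a-e^{-\psi}a'\big),\qquad\psi\in C_c(\Col_T)\text{ odd}.
\]
Their supremum is $\sD(\mu)/2$, as one sees by approximating truncations of $\frac12\log(a'/a)$. Hence $\sD(\mu)<\infty$ a.s.

\smallskip
{\it Step 2: cost.} Take $P=P^N$. For $\phi\in C_b(\R^3)$, $\beta'\in[0,\beta)$ and $\psi\in C_c(\Col_T)$, the function
\[
\il\mu_0,\phi\ir+\beta'\sE^\infty-\log\il f^{\rm in},e^{\phi+\beta'|v|^2}\ir+\il Q,\psi\ir-\int(e^\psi-1)a
\]
is allowed in \eqref{eq:sup}, by \eqref{eq:expmart} and the independence of the initial velocities. By the Donsker--Varadhan formula, the supremum over $\phi$ of the first three terms is $H(\mu_0|f^{\rm in})+\beta'(\sE^\infty-\sE(\mu_0))$. The supremum over $\psi$ of the last two is $\sA(q|a)$ if $Q$ has a density $q$, and is infinite otherwise. Therefore Definition \ref{def:adm}(iii) holds a.s., and the right side of \eqref{eq:rate} has expectation at most $l$.

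\smallskip
{\it Step 3: current.} Let $\varphi\in C_c^\infty(\R^4,\R^3)$, normalized so that $|\varphi^\sharp|\le\omega$. Choose even $\zeta_n\in C_c(\Col)$ with values in $[0,1]$ that equal one on
\begin{equation}\label{eq:Cn}
\Col^n=\{|x|\le n,\ |z|\ge1/n,\ \theta\ge1/n\}.
\end{equation}
Then $[(1-\zeta_n)\omega]\to0$. Indeed, \eqref{eq:omega} controls large $|x|$ and small $|z|$, and $\int_{\theta<1/n}\omega^2B\,d\sigma\to0$ uniformly for bounded $x$. By \eqref{eq:LZ2}, \eqref{eq:max} and Fatou's lemma,
\[
E\big|\il\sJ,\varphi\ir-\il Q,\zeta_n\varphi^\sharp\ir\big|\le\frac CL\big(1+e^L[(1-\zeta_n)\omega]\big)\qquad\text{for all }L>0.
\]
Thus the left side tends to zero as $n\to\infty$. Since $\zeta_n\varphi^\sharp$ is odd, $\il Q,\zeta_n\varphi^\sharp\ir=\int\zeta_n\varphi^\sharp j$. This tends to $\int\varphi^\sharp j$ by Lemma \ref{lem:net}. Using a countable dense set of $\varphi$, we conclude that a.s.\ $\il\sJ,\varphi\ir=\int\varphi^\sharp j$ for all $\varphi$.

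Finally, the equation $\partial_t\mu^N+\nabla\cdot\sJ^N=0$ on $(0,T)\times\R^3$ passes to the limit. As $\mu$ is continuous, this gives Definition \ref{def:adm}(iv). So $(\mu,Q)$ is admissible, $\sJ=\sJ_Q$, and $E[I(\mu,Q,\sJ)]\le l$. \qed

\subsection{Proof of Lemma \ref{lem:lln}}\label{sec:lln}
Let $\bar P^N$ be the law of the process with initial density $g_0^{\otimes N}$ and collision kernel $B_Nk+u$. Its total jump rate is bounded by an integrable function of time. Let $\mathcal G_t$ be its generator and $F_t$ its density at time $t$. We compare $F_t$ with $G^N_t=g_t^{\otimes N}$ by Yau's relative entropy method \cite{Yau}. Set
\[
W(v,v_*)=\int\Big(\frac{u'G'}G-u\Big)d\sigma,\qquad\bar W(v)=\int W(v,v_*)g(v_*)\,dv_*,\qquad\Psi=W-\bar W(v)-\bar W(v_*).
\]
These functions are bounded by $C\tau(t)$. Definition \ref{def:reg}(c) says that $\partial_tg=\bar Wg$. In particular $\il g,\bar W\ir=0$, so $\Psi$ has zero $g$-mean in each variable. Since $B_NGk$ is even, it does not contribute to $\mathcal G^*G^N$, and
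\[
U:=\frac{\mathcal G^*G^N-\partial_tG^N}{G^N}=\frac1N\sum_{i<j}W(v_i,v_j)-\sum_i\bar W(v_i)\le\frac1{2N}\sum_{i,j}\Psi(v_i,v_j)+C\tau .
\]
By comparison, $\varrho=F/G^N$ lies between the constants $\exp(\pm\int_0^T\|U\|_\infty dt)$. We may therefore differentiate the relative entropy. The inequality $\varrho\,\mathcal G\log\varrho\le\mathcal G\varrho$ gives
\[
\frac d{dt}H(F|G^N)=\int F\,\mathcal G\log\varrho-\int\varrho\,\partial_tG^N\le\int FU .
\]

We now use the following consequence of \cite[Theorem 4]{JW}. There are universal constants $c_0,C_0>0$ such that, if a measurable $\Psi_0$ satisfies $|\Psi_0|\le c_0$ and has zero $g$-mean in each variable, then
\[
\int\exp\Big\{\frac1N\sum_{i,j}\Psi_0(v_i,v_j)\Big\}\,g^{\otimes N}\le C_0\qquad\text{for all }N.
\]
Apply this to a small multiple of $\Psi/\tau$. The entropy inequality then gives $\int FU\le C\tau\,(H(F|G^N)+1)$. By Gronwall's lemma, $H(F_t|G_t^N)\le C$ uniformly in $t$ and $N$.

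By exchangeability, superadditivity of relative entropy and Pinsker's inequality, the four-particle marginal of $F_t$ converges to $g_t^{\otimes4}$ in total variation. Hence, for each $t$ and each bounded measurable $\Phi$,
\begin{equation}\label{eq:pairs}
\il\mu_t^N\otimes\mu_t^N,\Phi\ir\to\il G_t,\Phi\ir\quad\text{in }L^2(\bar P^N).
\end{equation}
Let $F^{(2)}$ be the two-particle marginal. Girsanov's formula for jump processes gives
\[
\frac1NH(\bar P^N|P^N)=H(g_0|f^{\rm in})+\frac{N-1}{2N}\int F^{(2)}B_N\,\ell\Big(k+\frac u{B_N}\Big).
\]
By \eqref{eq:regcost} and \eqref{eq:omega}, the $\sigma$-integral of $B_N\ell(k+u/B_N)$ converges pointwise and is at most $C(\il z\ir^\alpha+\tau\log\tau)$. The densities $F_t^{(2)}$ converge in $L^1$ and have a fixed second moment, and $\alpha<2$. So the right side tends to $I_0(g,q)$.

Lemma \ref{lem:tight} now shows that $\mu^N$ is tight with continuous limit points, and \eqref{eq:pairs} identifies the limit as $g$. For $\psi\in C_c(\Col_T)$, the difference between $\il Q^N,\psi\ir$ and its compensator under $\bar P^N$ has variance $O(1/N)$. The compensator converges to $\int\psi q$ by \eqref{eq:pairs}. \qed

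\subsection{Proof of Lemma \ref{lem:dense}}\label{sec:dense}
We need three auxiliary lemmas, whose proofs are in the Appendix. For $0<\eps\le1/4$, let $\Pi_\eps$ denote convolution with the centered Gaussian of covariance $\eps^2\,\mathrm{Id}$, on $\R^3$ or on $\R^6$. Let $p_\eps(x,\cdot)=\frac12\Pi_\eps(\delta_{(v,v_*)}+\delta_{(v_*,v)})$. The first lemma samples from $p_\eps(x,\cdot)$ by a random motion whose law does not depend on $w$ or $\hat z$.

\begin{lemma}\label{lem:rot}
For each $\eps$ and $r>0$ there is a random element $(\xi,\tilde r,O,\rho)$ of $\R^3\times(0,\infty)\times O(3)\times[0,1]$, whose law is measurable in $r$ and invariant under $O\mapsto-O$, with the following properties. Write $\lambda=(\tilde r/r)^\gamma$.
\begin{enumerate}[(i)]
\item If $x$ has center $w$ and relative velocity $r\hat z$, then the pair with center $w+\xi$ and relative velocity $\tilde rO\hat z$ has density $p_\eps(x,\cdot)$.
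\item Given $(\xi,\tilde r)$, the law of $O$ weighted by $1-\rho$ is a multiple of the Haar probability measure. Weighted by $\rho$, it is at most $2r^2\tilde r^2\eps^{-4}$ times that measure.
\item For some $\delta>0$, the variable $\lambda\rho+\rho^2/\lambda$ is bounded in $L^{1+\delta}$, uniformly in $r$ and $\eps$.
\item For fixed $r$, as $\eps\to0$, we have $(\xi,\tilde r,\rho)\to(0,r,1)$ and $\operatorname{dist}(O,\{\pm\mathrm{Id}\})\to0$ in probability.
\end{enumerate}
\end{lemma}

The second lemma bounds the cost of holding a smoothed measure at rest.

\begin{lemma}\label{lem:rest}
Let $\Lambda$ be a finite nonnegative measure on $\R^6$ that is invariant under exchange, and let $G=\Pi_\eps\Lambda$. Then
\[
\int_\Col B\big(\sqrt G-\sqrt{G'}\big)^2\le C_\eps\int\il z\ir^\alpha\,d\Lambda .
\]
\end{lemma}

The third says that an approximate collision invariant is close to an exact one. Let $\mathsf D_R$ be the compact set of all $(x,x')$ with the same $w$ and the same $|z|$ whose four velocities lie in $\mathbb B_R$. All angles are allowed here.

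\begin{lemma}\label{lem:inv}
There is a universal constant $C$ with the following property. For each $R\ge1$ and $\phi\in C^2(\R^3)$ there is a collision invariant $\zeta$ such that
\[
\|\phi-\zeta\|_{C^2(\mathbb B_R)}\le C\max_{|\bi|\le2}\ \sup_{\mathsf D_R}|\bn\partial^\bi\phi| ,
\]
where $\bi$ ranges over multi-indices.
\end{lemma}

We use Lemma \ref{lem:rot} to move a whole collision:
\[
S:(t,w,r,\hat z,\sigma)\mapsto(t,w+\xi,\tilde r,O\hat z,O\sigma).
\]
This random map preserves $\theta$ and commutes with reversal. Let $\mathbf E$ denote expectation over $(\xi,\tilde r,O,\rho)$. For a nonnegative function $\Theta$ of the collision and of these variables, define $\Sm[\Theta]$ by
\[
\int\psi\,\Sm[\Theta]=\int\mathbf E\big[(\psi\circ S)\,\Theta\big]\qquad\text{for all }\psi\ge0 .
\]
The map $\sigma\mapsto O\sigma$ preserves $d\sigma$. So Lemma \ref{lem:rot}(i) gives, for $F=F(t,x)$ invariant under exchange,
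\begin{equation}\label{eq:S1}
\Sm[\lambda BF]=B\,\Pi_\eps F .
\end{equation}
In particular, every $\Sm[\Theta]$ is absolutely continuous.

Under Haar measure, $(O\hat z,O\sigma)$ and $(O\sigma,O\hat z)$ have the same law. By Lemma \ref{lem:rot}(ii), for a nonnegative function $\Theta$ of the collision alone,
\begin{equation}\label{eq:S2}
\Sm[\lambda(1-\rho)\Theta]\text{ is always even},\qquad\Sm[\lambda\rho\Theta]\text{ is even if $\Theta$ is even}.
\end{equation}
For the same reason $\mathbf E[(1-\rho)\,\bn\phi\circ S]=0$. Applying Lemma \ref{lem:rot}(i) to both $x$ and $x'$, we get
\begin{equation}\label{eq:S3}
\mathbf E[\rho\,\bn\phi\circ S]=\bn\,\Pi_\eps\phi .
\end{equation}

Now fix a pair with $I_0(\mu,Q)<\infty$. We keep the notation \eqref{eq:split} and write $F=f\otimes f$ and $\bar\sE=\sup_t\sE(\mu_t)$. The construction depends on $\eps$ and on $R\ge2$. We let $R\to\infty$ first and $\eps\to0$ afterwards. Constants depend on $\eps$ or $R$ only where indicated.

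\smallskip
{\it Step 1: truncation of the net flux.} With $\Col^n$ as in \eqref{eq:Cn}, let
\[
\Omega=\{(t,x,\sigma):|x|\le R,\ (x,\sigma)\in\Col^n,\ y_1\le n\},
\]
and put
\[
m(t)=\int_\Col1_{\Omega^c}\,\omega j,\qquad m_1(t)=\int_\Col1_{\Omega^c}\,h(y_1)a,\qquad m_2(t)=\int_\Col1_{\Omega^c}\,\omega^2a .
\]
By \eqref{eq:omega} and the energy bound, $m_2\le C$, and the region $|x|>R$ contributes at most $CR^{\alpha-2}$ to $m_2$. By dominated convergence we can choose $n=n(R)\ge R$ such that $\int_0^Tm_2\le CR^{\alpha-2}$. Then $1_\Omega\to1$ pointwise as $R\to\infty$, and $\int_0^Tm_1\to0$ by Lemma \ref{lem:net}.

By \eqref{eq:young}, $Lm\le m_1+e^Lm_2$ for all $L>0$. The choice $L=1$ gives $\int_0^Tm\to0$. Next let $c=1-\alpha/2$ and choose $L=c\log(R+m(t))$. Since $e^L\le R^c+1+m$, we obtain
\begin{equation}\label{eq:mlog}
c\int_0^Tm\log(R+m)\le\int_0^Tm_1+CR^{-c}+C\int_0^Tm\longrightarrow0\qquad\text{as }R\to\infty .
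\end{equation}

\smallskip
{\it Step 2: the reservoir.} Let $\chi=\chi_1(\cdot/R)$, where $\chi_1$ is smooth with values in $[0,1]$, equals one on $\mathbb B_1$, and is supported in $\mathbb B_2$. The energy and the momentum that are missing from $\chi\mu_t$ are
\[
e_t=\bar\sE-\il\mu_t,\chi|v|^2\ir,\qquad\mathbf p_t=\il\mu_0,v\ir-\il\mu_t,\chi v\ir .
\]
Since momentum is conserved, $\mathbf p_t=\il\mu_t,(1-\chi)v\ir$, and so $|\mathbf p_t|\le e_t/R$. Hence
\[
\mathsf r_t=\Big(\il\mu_t,1-\chi\ir+\frac{9(\bar\sE-e_t)}{R^2}\Big)\delta_0+\frac32\sum_{l=1}^3\sum_\pm\Big(\frac{e_t}{R^2}\pm\frac{\mathbf p_t\cdot\be_l}R\Big)\delta_{\pm R\be_l/3}
\]
is a nonnegative measure. It has momentum $\mathbf p_t$, energy $e_t$, and mass at most $10\bar\sE/R^2$. Let $\mx_R$ be the Maxwellian with covariance $R^2\,\mathrm{Id}$, and set
\[
\eta_t=\chi\mu_t+\mathsf r_t+R^{-3}\mx_R .
\]
This measure has constant mass $Z=1+9\bar\sE R^{-2}+R^{-3}$, constant momentum, and constant energy $\bar\sE+3/R$. Its total variation distance from $\mu_t$ is at most $CR^{-2}$.

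On $\Omega$ all four velocities lie in $\mathbb B_R$, so $\bn(\chi\phi)=\bn\phi$ there. The weights of $\mathsf r_t$ are affine functions, with bounded coefficients, of the five numbers $\il\mu_t,\chi\zeta(\cdot/R)\ir$, where $\zeta$ is one of $1,v_1,v_2,v_3,|v|^2$. By Definition \ref{def:adm}(iv) and \eqref{eq:test}, these numbers are absolutely continuous in $t$. Their derivatives are at most $Cm(t)$ in size, because $\Omega$ does not contribute. Consequently, for smooth $\phi$,
\begin{equation}\label{eq:defect}
\frac d{dt}\il\chi\mu_t+\mathsf r_t,\phi\ir=\int_\Col1_\Omega\,\bn\phi\;j+\il\mathsf d_t,\phi\ir,\qquad\il\mathsf d_t,\phi\ir:=\int_\Col1_{\Omega^c}\,\bn(\chi\phi)\;j+\il\dot{\mathsf r}_t,\phi\ir ,
\end{equation}
and $|\il\mathsf d_t,\phi\ir|\le Cm(t)\|\phi\|_{C^2(\mathbb B_{2R})}$. Since $\eta_t$ satisfies the conservation laws, the defect $\mathsf d_t$ vanishes on collision invariants for a.e.\ $t$.

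\smallskip
{\it Step 3: collisions that produce the defect.} By Lemma \ref{lem:inv},
\[
|\il\mathsf d_t,\phi\ir|\le Cm(t)\max_{|\bi|\le2}\ \sup_{\mathsf D_{2R}}|\bn\partial^\bi\phi| .
\]
The Hahn--Banach and Riesz theorems give signed measures $\pi_{t,\bi}$ on $\mathsf D_{2R}$ with
\[
\il\mathsf d_t,\phi\ir=\sum_{|\bi|\le2}\il\pi_{t,\bi},\bn\partial^\bi\phi\ir,\qquad\sum_{|\bi|\le2}\|\pi_{t,\bi}\|_{TV}\le Cm(t).
\]
They can be chosen measurably in $t$. Indeed, on a weak-$*$ compact ball of such families of measures, the values of the right side on monomials define a continuous map into $\R^{\mathbb N}$. A continuous map on a compact metric space has a Borel right inverse on its image, and we apply this inverse to $\mathsf d_t/m(t)$. Where $m(t)=0$ we take $\pi_{t,\bi}=0$.

With $\partial_w=\nabla_v+\nabla_{v_*}$, define
\[
\Sigma_t(x)=\sum_{|\bi|\le2}(-\partial_w)^\bi\int\big[p_\eps(x_1',x)-p_\eps(x_1,x)\big]\,\pi_{t,\bi}(dx_1,dx_1'),\qquad\hat\jmath=\frac1{2\pi}(\Sigma'-\Sigma)_+ .
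\]
The function $\Sigma_t$ is invariant under $z\mapsto-z$. Its average over $\hat z$ is zero, because $x_1$ and $x_1'$ have the same center and the same relative speed. It therefore has zero average over every hemisphere. With $\Phi(x)=\phi(v)+\phi(v_*)$, this gives
\begin{equation}\label{eq:repair}
\int_\Col\bn\phi\;\hat\jmath=\frac1{2\pi}\int_\Col\Phi\,(\Sigma-\Sigma')=\int_{\R^6}\Phi\,\Sigma_t\,dx=\il\mathsf d_t,\Pi_\eps\phi\ir .
\end{equation}
On $\mathsf D_{2R}$ we have $|x_1|\le3R$. Also $\nabla_z\Sigma=0$ at $z=0$. Gaussian bounds, together with Taylor's formula for $|z|\le1$, yield
\begin{equation}\label{eq:jhat}
\int_\Col\hat\jmath\le C_\eps m(t),\qquad\hat\jmath\le C_\eps m(t)\,(1\wedge|z|^2)\,e^{-(|x|-4R)_+^2}.
\end{equation}
Let $\mx=\Pi_\eps\mx_R$ and $\Gamma=R^{-6}\,\mx\otimes\mx$. Then $\Gamma\ge C^{-1}R^{-12}e^{-|x|^2/(2R^2)}$. Condition \ref{cond:B} gives $B\wedge1\ge C^{-1}(1\wedge|z|^2)\il z\ir^{-3}$. Therefore
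\begin{equation}\label{eq:jhat2}
\hat\jmath\le C_\eps R^{15}m(t)\,(B\wedge1)\,\Gamma .
\end{equation}

\smallskip
{\it Step 4: the approximating pair.} Let $g_t=Z^{-1}\Pi_\eps\eta_t$ and $G=g\otimes g$. The measures $\chi\mu_t+\mathsf r_t$ are supported in $\mathbb B_{2R}$, so $g_t/\mx$ is bounded below and is bounded in $C^2$, uniformly in $t$. Thus $g$ has the form required in Definition \ref{def:reg}. Write
\[
\eta_t\otimes\eta_t=1_{|x|\le R}F_t+\Lambda_t+R^{-6}\mx_R\otimes\mx_R .
\]
The measure $\Lambda_t$ is nonnegative, has mass at most $CR^{-2}$, and has a bounded second moment. By H\"older's inequality,
\begin{equation}\label{eq:Lambda}
\int\il z\ir^\alpha\,d\Lambda_t\le CR^{\alpha-2}.
\end{equation}
By \eqref{eq:S1}, the typical flux along $g$ is $\frac12BG=Z^{-2}(a_1+a_2+a_3)$, where
\[
a_1=\Sm[1_{|x|\le R}\,\lambda a],\qquad a_2=\tfrac12B\,\Pi_\eps\Lambda,\qquad a_3=\tfrac12B\Gamma .
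\]
Let $Y_R=\rho y_0+Z\rho\lambda^{-1}1_\Omega y_1$, so that $Y_R\ge-1$. Define $\tilde q=Z^{-2}(q_1+q_2+q_3)$ by
\[
q_1=\Sm[1_{|x|\le R}\,\lambda(1+Y_R)a],\qquad q_2=a_2\wedge a_2',\qquad q_3=a_3+Z\hat\jmath .
\]
The reason for this choice is the identity
\[
\lambda(1+Y_R)a=\lambda(1-\rho)a+\lambda\rho\,(q\wedge q')+Z\rho1_\Omega\,j .
\]
By \eqref{eq:S2}, the first two terms give even fluxes, and $q_2$ and $a_3$ are even as well. Hence $\tilde q=\frac12G(Bk+u)$, where $k\ge0$, $Gk$ is even, and
\[
\tfrac12Gu=Z^{-1}\big(\Sm[\rho1_\Omega\,j]+\hat\jmath\big).
\]
Equation \eqref{eq:defect} for the test function $\Pi_\eps\phi$, together with \eqref{eq:S3} and \eqref{eq:repair}, gives Definition \ref{def:reg}(c).

On $\Omega$ we have $j\le C_RF$. By Lemma \ref{lem:rot}(ii), $\Sm[\rho1_\Omega j]$ is at most $C_{R,\eps}|z|^2$ times the average over $\hat z$ of $\Pi_\eps(1_{|x|\le R}F)$. It is therefore at most $C_{R,\eps}|z|^2e^{-|x|^2}\le C_{R,\eps}(B\wedge1)\Gamma$. Since $G\ge Z^{-2}\Gamma$, it follows from \eqref{eq:jhat2} and \eqref{eq:mlog} that Definition \ref{def:reg}(b) holds with $\tau=C_{R,\eps}(1+m)$.

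To obtain (a), let $k_0=1\wedge(G'/G)$. For $i\ge1$, replace $k$ by $k_0$ outside the set $\{(x,\sigma)\in\Col^i,\ k\le ik_0\}$. This set is invariant under reversal because $k/k_0$ is even, so the resulting pair is regular. The flux $\frac12G(Bk_0+u)$ has finite cost by \eqref{eq:regcost}, and $\tilde q$ has finite cost by Step 5 below. By dominated convergence, as $i\to\infty$ the modified fluxes converge vaguely to $\tilde q$, and their costs converge to that of $\tilde q$. The topologies involved are metrizable. It therefore remains to show that, in the iterated limit, $(g,\tilde q)\to(\mu,Q)$ and $\limsup I_0(g,\tilde q)\le I_0(\mu,Q)$.

\smallskip
{\it Step 5: convergence of the flux and of its cost.} By subadditivity, the cost of $\tilde q$ is at most $\sum_{l=1}^3\sA(q_l|a_l)$. The inequality $\ell(y)\le2(1-\sqrt y)^2$ for $y\le1$, Lemma \ref{lem:rest} and \eqref{eq:Lambda} give $\sA(q_2|a_2)\le C_\eps R^{\alpha-2}$. By \eqref{eq:jhat}, \eqref{eq:jhat2} and \eqref{eq:mlog},
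\[
\sA(q_3|a_3)\le\int Z\hat\jmath\,\log\Big(1+\frac{Z\hat\jmath}{a_3}\Big)\le C_\eps\int_0^Tm\log(R+m)\longrightarrow0\qquad\text{as }R\to\infty .
\]
For the main term, Jensen's inequality gives
\[
\sA(q_1|a_1)\le\int\mathbf E\big[\lambda\,\ell(1+Y_R)\big]\,a ,
\]
and \eqref{eq:h} gives
\begin{equation}\label{eq:major}
\lambda\,\ell(1+Y_R)\le C\Big(1+\lambda\rho+\frac{\rho^2}\lambda\Big)\big(h(y_0)+h(y_1)\big).
\end{equation}
As $R\to\infty$, $Y_R\to Y:=\rho y_0+\rho\lambda^{-1}y_1$. As $\eps\to0$, for each fixed collision, $\lambda\to1$ and $Y\to y_0+y_1$ in probability. By \eqref{eq:major} and Lemma \ref{lem:rot}(iii), both limits pass through $\mathbf E$, and the expectations are at most $C(h(y_0)+h(y_1))$. Lemma \ref{lem:net} and dominated convergence yield
\begin{equation}\label{eq:costconv}
\lim_{\eps\to0}\lim_{R\to\infty}\int\mathbf E\big[\lambda\,\ell(1+Y_R)\big]\,a=\int\ell(1+y_0+y_1)\,a=\sA(q|a).
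\end{equation}

Next let $\psi\in C_c(\Col_T)$ with $0\le\psi\le1$. By \eqref{eq:Lambda}, \eqref{eq:jhat} and the definition of $\Gamma$, $\int\psi(q_2+q_3)\to0$ as $R\to\infty$. For $q_1$ we have
\[
\int\psi q_1=\int1_{|x|\le R}\,\mathbf E\big[(\psi\circ S)\,\lambda(1+Y_R)\big]\,a .
\]
By Lemma \ref{lem:rot}(iv), the integrand tends pointwise to $\psi q$ in the iterated limit. By \eqref{eq:young} it is at most
\[
\mathbf E[\lambda\,\ell(1+Y_R)]\,a+4\,\mathbf E[\lambda\,\psi\circ S]\,a .
\]
Each of these two functions converges pointwise, and its integral converges to the integral of its limit. For the first this is \eqref{eq:costconv}. For the second, \eqref{eq:S1} gives $\int\mathbf E[\lambda\,\psi\circ S]a=\frac12\int\psi B\,\Pi_\eps F\to\int\psi a$. The generalized dominated convergence theorem now gives $\int\psi\tilde q\to\int\psi q$. Also $g_t\to\mu_t$ weakly, uniformly in $t$, by Step 2.

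\smallskip
{\it Step 6: the initial cost.} The energy of $g_t$ is constant, so the middle term of \eqref{eq:rate} vanishes for $g$. With $\varrho_0=\log f^{\rm in}+\beta|v|^2$,
\[
H(g_0|f^{\rm in})=\sH(g_0)+\beta\sE(g_0)-\il g_0,\varrho_0\ir .
\]
In the iterated limit $\sE(g_0)\to\bar\sE$. Moreover $g_0\to\mu_0$ in total variation, since $\mu_0$ has a density. Condition \ref{cond:init} then gives $\il g_0,\varrho_0\ir\to\il\mu_0,\varrho_0\ir$. For fixed $\eps$, the densities $g_0$ are uniformly bounded, have bounded energy, and converge in $L^1$ to $\Pi_\eps\mu_0$ as $R\to\infty$. Hence $\sH(g_0)\to\sH(\Pi_\eps\mu_0)\le\sH(\mu_0)$. It follows that
\[
\limsup_{\eps\to0}\lim_{R\to\infty}H(g_0|f^{\rm in})\le H(\mu_0|f^{\rm in})+\beta\big(\bar\sE-\sE(\mu_0)\big).
\]
Together with Step 5, this proves the lemma. \qed

\appendix
\section{}

\subsection{Proof of Lemma \ref{lem:net}}
We have $(1-\sqrt y)^2\le\ell(y)$ for $y\ge0$, and $\ell(y)\le2(1-\sqrt y)^2$ for $y\le1$. If $q\wedge q'=q$, or if $q\wedge q'\ge a$, then $a\ell(1+y_0)\le a\ell(q/a)$. In the remaining case $q\wedge q'=q'<a$, and
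\[
a\,\ell(1+y_0)\le2\big(\sqrt a-\sqrt{q'}\big)^2\le4\big(\sqrt a-\sqrt{a'}\big)^2+4a'\ell(q'/a').
\]
Thus $\int h(y_0)a\le5\sA(q|a)+4\sD(\mu)$. Since $y_1=(q/a-1)-y_0$, \eqref{eq:h} gives $\int h(y_1)a<\infty$. Finally, $\omega j\le h(y_1)a+e\,\omega^2a$ by \eqref{eq:young}, and $\omega^2a$ is integrable by \eqref{eq:omega}. \qed

\subsection{Proof of Lemma \ref{lem:rot}}
Under $\Pi_\eps$, the center and the relative velocity receive independent Gaussian increments $\xi$ and $\sqrt2\,\eps\,\xi_1$, where $\xi_1$ is standard. Let $\tilde r=|z+\sqrt2\,\eps\,\xi_1|$. Its law depends on $z$ only through $r$. Put $\kappa=r\tilde r/(2\eps^2)$. Under $p_\eps(x,\cdot)$, given $(\xi,\tilde r)$, the new direction $\hat y$ has density
\[
\frac\kappa{\sinh\kappa}\cosh(\kappa\,\hat z\cdot\hat y)
\]
with respect to the uniform probability on $S^2$. We lift this density to $O(3)$.

For a rotation $O$ with unit axis $\mathbf n$ and angle $\phi\in[0,\pi]$, put $U=\sin^2(\phi/2)$. Then
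\[
u:=\tfrac14|O\hat z-\hat z|^2=U\,|\mathbf n\times\hat z|^2 .
\]
Under Haar measure on $SO(3)$, the axis is uniform and independent of $U$, the density of $U$ is $\frac2\pi U^{1/2}(1-U)^{-1/2}$, and $u$ is uniform on $[0,1]$. Replacing $U$ by $u_0U$, where $0<u_0<1$, therefore makes $O\hat z$ uniform on the cap $\{u<u_0\}$, whatever $\hat z$ is. In terms of densities, the map $O\mapsto O\hat z$ sends $1_{U<u_0}\sqrt{(1-U)/(u_0-U)}$ to $1_{u<u_0}$.

The function $c(u)=2\cosh(\kappa(1-2u)_+)-2$ is $C^1$ and nonincreasing, with $c(1)=0$ and $|\dot c|\le4\kappa\sinh\kappa$. Superposing caps, we see that
\[
k_\kappa(O)=\sqrt{1-U}\int_U^1\frac{-\dot c(u_0)}{\sqrt{u_0-U}}\,du_0
\]
is sent to $c(u)$, and that $0\le k_\kappa\le8\kappa\sinh\kappa$. Extend $k_\kappa$ to $O(3)$ by $k_\kappa(-O)=k_\kappa(O)$. Since $1-2u=\hat z\cdot\hat y$, the extension is sent to $\frac12(c(u)+c(1-u))=\cosh(\kappa\,\hat z\cdot\hat y)-1$.

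Given $(\xi,\tilde r)$, let $O$ have density $\frac\kappa{\sinh\kappa}(1+k_\kappa)$ with respect to Haar measure, and set
\[
\rho=\frac{k_\kappa(O)}{1+k_\kappa(O)} .
\]
Then (i) and (ii) hold, and $\rho\le10(1\wedge\kappa)^2$.

For (iii) we may scale so that $\sqrt2\,\eps=1$. Let $r_-\le r_+$ be the numbers $r,\tilde r$ in increasing order, so that $r_+-r_-\le|\xi_1|$ and $\kappa=r_-r_+$. Separating the cases $r_+>2|\xi_1|$ and $r_+\le2|\xi_1|$ gives
\[
(1\wedge\kappa)\,\frac{r_+}{r_-}=\min\Big\{\frac{r_+}{r_-},\ r_+^2\Big\}\le2+4|\xi_1|^2 .
\]
Since $|\gamma|\le4$, this bounds $\rho^2/\lambda$ by a polynomial in $|\xi_1|$. If $0\le\gamma<2$, it bounds $\lambda\rho$ in the same way. If $-3<\gamma<0$, choose $\delta$ with $\gamma_1=|\gamma|(1+\delta)<3$. Then $\mathbf E\lambda^{1+\delta}=|z|^{\gamma_1}\,\mathbf E|z+\xi_1|^{-\gamma_1}$ is bounded uniformly in $z$.

For (iv), it is clear that $(\xi,\tilde r)\to(0,r)$ and $\kappa\to\infty$. Also $\mathbf E[1-\rho\mid\tilde r]=\kappa/\sinh\kappa\to0$. By (i), for each fixed $\hat z$ the distance from $O\hat z$ to $\{\pm\hat z\}$ tends to zero in probability. Applying this to $\be_1,\be_2,\be_3$ and their normalized sum shows that $O$ approaches $\{\pm\mathrm{Id}\}$. \qed

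\subsection{Proof of Lemma \ref{lem:rest}}
The integrand is convex and homogeneous of degree one in $(G,G')$. It therefore suffices to treat $G=p_\eps(x_0,\cdot)$. This density is a function of $(w,|z|)$ multiplied by $\cosh(z\cdot z_0/(2\eps^2))$. Let $d=\min_\pm|z\pm z_0|$. The derivative of $\log\cosh y$ is at most $1\wedge|y|$ in size. So for $|z|\le1$,
\[
|\log(G'/G)|\le C_\eps\,\theta|z|^2|z_0|^2\le C_\eps(1+d)^2\,\theta|z|^2 .
\]
For $|z|>1$ we use $(z-z')\cdot z=\frac12|z-z'|^2$ to get
\[
|\log(G'/G)|\le C_\eps|(z-z')\cdot z_0|\le C_\eps\big(\theta|z|\,d+\theta^2|z|^2\big).
\]
In both cases $1\wedge|\log(G'/G)|\le C_\eps(1+d)^2\omega$. Now $(\sqrt G-\sqrt{G'})^2\le(G+G')(1\wedge|\log(G'/G)|)^2$. Using the reversal and \eqref{eq:omega},
\[
\int_\Col B\big(\sqrt G-\sqrt{G'}\big)^2\le C_\eps\int_{\R^6}G\,(1+d)^4\il z\ir^\alpha\,dx\le C_\eps\il z_0\ir^\alpha .
\]
The last step holds because $\il z\ir\le\il z_0\ir+d$ and $d$ has Gaussian tails under $G$. \qed

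\subsection{Proof of Lemma \ref{lem:inv}}
We first show that if $\phi$ is continuous and $|\bn\phi|\le1$ on $\mathsf D_R$, then on $\mathbb B_R$ it is within a universal constant of a collision invariant. This is a local form of the stability of orthogonally additive functions \cite{GS}, and the proof follows the usual lines. By scaling we take $R=1$, and we may assume $\phi(0)=0$. Below, $\approx$ means equality up to an error bounded by a universal constant.

Suppose that $\eta$ is continuous on $[0,1]$ and $|\eta(t+u)-\eta(t)-\eta(u)|\le c$ whenever $t,u\ge0$ and $t+u\le1$. We claim that
\begin{equation}\label{eq:cauchy}
|\eta(t)-t\eta(1)|\le3c .
\end{equation}
We may assume $\eta(1)=0$. Let $M=\max|\eta|$. Comparing $\eta(2t)$ with $2\eta(t)$ gives $|\eta|\le(M+c)/2$ on $[0,1/2]$. Since $|\eta(t)+\eta(1-t)|\le c$, we get $M\le(M+c)/2+c$, which proves the claim.

The two diagonals of a rectangle form a collision. Hence $\phi(v+\tilde v)\approx\phi(v)+\phi(\tilde v)$ whenever $v\perp\tilde v$ and $|v+\tilde v|\le1$. The same holds for $\phi_\pm(v)=\frac12(\phi(v)\pm\phi(-v))$.

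The collision from $(v,-v)$ to $(|v|\be_1,-|v|\be_1)$ shows that $\phi_+(v)\approx\eta(|v|^2)$, where $\eta(t)=\phi_+(\sqrt t\,\be_1)$. So $\eta$ is approximately additive, and \eqref{eq:cauchy} gives $\phi_+(v)\approx\eta(1)|v|^2$.

For $\phi_-$, let $t,u\ge0$ with $t+u\le1$. The vectors $t\be_1+\sqrt{tu}\,\be_2$ and $u\be_1-\sqrt{tu}\,\be_2$ are orthogonal. Therefore
\[
\phi_-((t+u)\be_1)\approx\phi_-(t\be_1)+\phi_-(\sqrt{tu}\,\be_2)+\phi_-(u\be_1)+\phi_-(-\sqrt{tu}\,\be_2)=\phi_-(t\be_1)+\phi_-(u\be_1).
\]
The same holds on the other axes. By \eqref{eq:cauchy}, $\phi_-(v)\approx\sum_l\phi_-(v_l\be_l)\approx\sum_lv_l\,\phi_-(\be_l)$. This proves the uniform estimate.

Now let $R\ge1$ and suppose that the maximum in the lemma is at most one. Derivatives of collision invariants are collision invariants. So, after subtracting one, we may assume that $|\phi|\le C$ on $\mathbb B_R$. For $|\bi|\le2$, the uniform estimate gives an invariant $\zeta_\bi$ with $|\partial^\bi\phi-\zeta_\bi|\le C$ on $\mathbb B_R$. Fix a smooth $\chi_0\ge0$, not identically zero, supported in the interior of $\mathbb B_1$. For $\zeta=1,v_1,v_2,v_3,|v|^2$, integration by parts shows that $\int(\partial^\bi\phi)(Rv)\,\chi_0(v)\zeta(v)\,dv$ is bounded uniformly in $R\ge1$. The same is then true with $\zeta_\bi$ in place of $\partial^\bi\phi$. Since the invariants form a five-dimensional space, $|\zeta_\bi|\le C$ on $\mathbb B_R$. Thus $|\partial^\bi\phi|\le C$ on $\mathbb B_R$. \qed

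\begin{thebibliography}{99}

\bibitem{BBBC} G.~Basile, D.~Benedetto, L.~Bertini, and E.~Caglioti, {\em Asymptotic probability of energy increasing solutions to the homogeneous Boltzmann equation}, Ann. Appl. Probab., {\bf 34} (2024); arXiv:2202.07311.

\bibitem{BBBO} G.~Basile, D.~Benedetto, L.~Bertini, and C.~Orrieri, {\em Large deviations for Kac-like walks}, J. Stat. Phys., {\bf 184} (2021); arXiv:2101.05481.

\bibitem{BGSS} T.~Bodineau, I.~Gallagher, L.~Saint-Raymond, and S.~Simonella, {\em Statistical dynamics of a hard sphere gas: fluctuating Boltzmann equation and large deviations}, Ann. of Math., {\bf 198} (2023), 1047--1201.

\bibitem{BC} A.~Budhiraja and M.~Conroy, {\em Asymptotic behavior of stochastic currents under large deviation scaling with mean field interaction and vanishing noise}, arXiv preprint (2020).

\bibitem{CDDW} J.~A.~Carrillo, M.~G.~Delgadino, L.~Desvillettes, and J.~Wu, {\em The Landau equation as a gradient flow}, arXiv:2007.08591.

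\bibitem{DH} M.~H.~Duong and Z.~He, {\em Gradient flow approach to Landau equation: A cross-product structure}, arXiv:2609.07466.

\bibitem{DE} P.~Dupuis and R.~S.~Ellis, ``A Weak Convergence Approach to the Theory of Large Deviations'', Wiley, New York, 1997.

\bibitem{Erb} M.~Erbar, {\em A gradient flow approach to the Boltzmann equation}, J. Eur. Math. Soc., {\bf 26} (2024).

\bibitem{FB} O.~Feliachi and F.~Bouchet, {\em Dynamical large deviations for plasmas below the Debye length and the Landau equation}, J. Stat. Phys., {\bf 183} (2021); arXiv:2101.04455.

\bibitem{FGGT} F.~Flandoli, M.~Gubinelli, M.~Giaquinta, and V.~M.~Tortorelli, {\em Stochastic currents}, Stochastic Process. Appl., {\bf 115} (2005), 1583--1601.

\bibitem{FM} N.~Fournier and S.~Mischler, {\em Propagation of chaos for the homogeneous Boltzmann equation with moderately soft potentials}, arXiv:2512.24065.

\bibitem{GS} R.~Ger and J.~Sikorska, {\em Stability of the orthogonal additivity}, Bull. Polish Acad. Sci. Math., {\bf 43} (1995), 143--151.

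\bibitem{GH} B.~Gess and D.~Heydecker, {\em A rescaled zero-range process for the porous medium equation: hydrodynamic limit, large deviations and gradient flow}, arXiv preprint (2023).

\bibitem{Hey1} D.~Heydecker, {\em Kac's process with hard potentials and a moderate angular singularity}, Arch. Ration. Mech. Anal., {\bf 244} (2022).

\bibitem{Hey2} D.~Heydecker, {\em Large deviations of Kac's conservative particle system and energy non-conserving solutions to the Boltzmann equation: a counterexample to the predicted rate function}, Ann. Appl. Probab., {\bf 33} (2023); arXiv:2103.14550.

\bibitem{JW} P.-E.~Jabin and Z.~Wang, {\em Quantitative estimates of propagation of chaos for stochastic systems with $W^{-1,\infty}$ kernels}, Invent. Math., {\bf 214} (2018), 523--591.

\bibitem{Jak} A.~Jakubowski, {\em On the Skorokhod topology}, Ann. Inst. H. Poincar\'e Probab. Statist., {\bf 22} (1986), 263--285.

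\bibitem{Kac} M.~Kac, {\em Foundations of kinetic theory}, Proc. Third Berkeley Symp. Math. Statist. Probab., vol.~III, 1956, 171--197.

\bibitem{Leo} C.~L\'eonard, {\em On large deviations for particle systems associated with spatially homogeneous Boltzmann type equations}, Probab. Theory Related Fields, {\bf 101} (1995), 1--44.

\bibitem{LW} X.~Lu and B.~Wennberg, {\em Solutions with increasing energy for the spatially homogeneous Boltzmann equation}, Nonlinear Anal. Real World Appl., {\bf 3} (2002), 243--258.

\bibitem{LZ} T.~J.~Lyons and W.~Zheng, {\em A crossing estimate for the canonical process on a Dirichlet space and a tightness result}, Ast\'erisque, {\bf 157--158} (1988), 249--271.

\bibitem{Mar} M.~Mariani, {\em A $\Gamma$-convergence approach to large deviations}, Ann. Sc. Norm. Super. Pisa Cl. Sci., {\bf 18} (2018), 951--976.

\bibitem{MM} S.~Mischler and C.~Mouhot, {\em Kac's program in kinetic theory}, Invent. Math., {\bf 193} (2013), 1--147.

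\bibitem{Orr} C.~Orrieri, {\em Large deviations for interacting particle systems: joint mean-field and small-noise limit}, Electron. J. Probab., {\bf 25} (2020), 1--44.

\bibitem{Rez} F.~Rezakhanlou, {\em Large deviations from a kinetic limit}, Ann. Probab., {\bf 26} (1998), 1259--1340.

\bibitem{Vil} C.~Villani, {\em On a new class of weak solutions to the spatially homogeneous Boltzmann and Landau equations}, Arch. Rational Mech. Anal., {\bf 143} (1998), 273--307.

\bibitem{VilRev} C.~Villani, {\em A review of mathematical topics in collisional kinetic theory}, in ``Handbook of Mathematical Fluid Dynamics'', vol.~I, North-Holland, 2002, 71--305.

\bibitem{Yau} H.-T.~Yau, {\em Relative entropy and hydrodynamics of Ginzburg--Landau models}, Lett. Math. Phys., {\bf 22} (1991), 63--80.

\end{thebibliography}
\end{document}
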